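\documentclass[a4paper]{article}

\usepackage{amssymb, amsmath, amsthm, mathtools}

\numberwithin{equation}{section}

\title{Averages and Hilbert transforms along Lipschitz direction fields: A multiparameter obstruction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}
\maketitle

\begin{abstract}
We construct a smooth direction field in $\R^n$, $n\ge2$, arbitrarily close to a constant one, along which Lebesgue's differentiation theorem fails and the Hilbert transform diverges for a function that lies in $L(\log L)^a$ for every $a<n$. Thus Zygmund's problem has a negative answer even in the class $L(\log L)^{n-1}$, which suffices for differentiation by boxes. We also show that the $L^p$ constants in the conjectures of Zygmund and Stein grow at least exponentially with the dimension, and that Stein's conjecture in $\R^{n+1}$ implies Zygmund's conjecture in $\R^n$.
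\end{abstract}

\section{Introduction}

Let $n\ge 2$. To a map $u=(u_2,\dots,u_n):\R^n\to\R^{n-1}$ we associate the direction field $v=(1,u)$ and the operators
\begin{equation}
A_rf(x)=\frac1{2r}\int_{-r}^r f(x-tv(x))\,dt,\qquad M_vf(x)=\sup_{0<r<1}A_r|f|(x),
\end{equation}
\begin{equation}
H_v^rf(x)=\int_{r<|t|<1}f(x-tv(x))\frac{dt}t,\qquad H_vf(x)=\lim_{r\to0}H_v^rf(x).
\end{equation}
We call $v$ \emph{admissible} if $\|u\|_\infty<1/2$ and $\|u\|_{Lip}<1/2$. In this case the maps $x\mapsto x-tv(x)$, $|t|\le1$, are uniformly bi-Lipschitz. Hence for $f\in L^1(\R^n)$ the function $t\mapsto f(x-tv(x))$ is integrable on $[-1,1]$ for almost every $x$.

Zygmund asked whether $A_rf\to f$ almost everywhere for Lipschitz fields, and Stein asked whether $H_v$ is bounded. Both questions are usually posed in $L^2$; see the memoir of Lacey and Li \cite{LL} and the survey of Di Plinio and Parissis \cite{DP2}. Real analytic fields were treated by Bourgain \cite{Bo2} and by Stein and Street \cite{SS}. In the plane, $L^p$ bounds for the Hilbert transform were proved by Bateman and Thiele \cite{BT} for fields of one variable and $p>3/2$. Guo and Thiele \cite{GT} obtained all $1<p<\infty$ for lacunary roundings of Lipschitz fields; see also \cite{DP1}. Recently OpenAI \cite{OA} proved Stein's conjecture in $L^2(\R^2)$.

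These results concern $L^p$ with $p>1$, and do not say how rough $f$ may be. For a constant field $L^1$ is enough. For the planar field $u(x)=x_1$, the substitution $z=x_2-x_1^2/2$ turns our operators into those along a parabola, and $L\log\log L$ is enough by a theorem of Seeger, Tao and Wright \cite{STW}. A much larger loss occurs in the classical theorem on $n$-parameter averages.

\begin{thm}[\cite{JMZ}, \cite{Sa}]\label{jmz}
If $|f|(\log^+|f|)^{n-1}$ is locally integrable on $\R^n$, then for almost every $x$ the averages of $f$ over axis parallel boxes shrinking to $x$ converge to $f(x)$. No larger Orlicz class has this property.
\end{thm}

The averages $A_r$ have a single parameter, and each is bounded on $L^1$. Our main result is that they can nevertheless behave worse than boxes, by almost a full logarithm. Let $Q=(0,1)^n$.

\begin{thm}\label{main}
Let $n\ge2$, $K\ge1$ and $\epsilon>0$. There are a $C^\infty$ map $u$, vanishing outside $Q$ and with $\|u\|_{C^K}<\epsilon$, and a set $E\subset Q$ with $|E|>1-\epsilon$, such that the following holds. Let $\Phi:[0,\infty)\to[0,\infty)$ be nondecreasing, with $\Phi(0)=0$ and
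\begin{equation}\label{phi}
\Phi(s)=o\Big(s\Big(\frac{\log s}{\log\log s}\Big)^n\Big),\qquad s\to\infty.
\end{equation}
Then there is $f\in L^1(Q)$ with $\int\Phi(|f|)<\infty$ such that for almost every $x\in E$
\begin{equation}\label{div}
\limsup_{r\to0}A_r|f|(x)=\infty,\qquad \limsup_{r\to0}|H_v^rf(x)|=\infty .
\end{equation}
\end{thm}

In the plane, then, neither $L\log L$ nor $L(\log L)^{a}$ with $a<2$ suffices for differentiation along smooth fields. In every dimension we may take $f$ so that Theorem \ref{jmz} applies to $|f|$ in every coordinate frame. Dividing $v$ by its length only reparametrizes the lines, so the theorem holds for unit fields as well.\\

The construction rests on a martingale model, which has consequences in $L^p$ of its own. Write $p'=p/(p-1)$, and let $h_p$ be the norm on $L^p(\R)$ of convolution with $p.v.\,1/t$.

\begin{thm}\label{lp}
Let $n\ge 2$, $1<p<\infty$, $K\ge1$ and $\epsilon>0$. With the suprema taken over all smooth $u$ with $\|u\|_{C^K}<\epsilon$, we have
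\begin{equation}
\sup_v\|M_v\|_{L^p\to L^p}\ge (p')^n,\qquad \sup_v\|H_v\|_{L^p\to L^p}\ge (p')^{n-1}h_p.
\end{equation}
\end{thm}

In particular neither conjecture has a dimension-free form: in $L^2(\R^n)$ the constants are at least $2^n$ and $2^{n-1}\pi$. We complement this with a relation between the two conjectures. Let ${\bf M}_{n,p}$ and ${\bf H}_{n,p}$ be the suprema of the $L^p(\R^n)$ operator norms of $M_v$ and $H_v$ over admissible fields, with $H_v$ acting on Schwartz functions.

\begin{thm}\label{imp}
For $n\ge2$ and $1<p<\infty$ we have ${\bf M}_{n,p}\le\frac32{\bf H}_{n+1,p}$.
\end{thm}

We do not decide whether these constants are finite for $n\ge3$, and we do not claim that the exponent $n$ in \eqref{phi} is optimal.\\

The mechanism is the following. After an anisotropic rescaling, the Lipschitz condition allows the speed of the $i$-th coordinate to depend arbitrarily on the first $i-1$ coordinates. The radius $r$ may depend on all of them. This is enough to choose $n$ averaging parameters one after another and to store them as the digits of $\log(1/r)$. The additional logarithm in Theorem \ref{main} comes from using the second coordinate once more, at a much finer scale. The motion already present in that coordinate then has to be cancelled by oscillations in the first. This is affordable because the relevant exponents are sums from two arithmetic progressions with the same step.

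Several ingredients are borrowed. Martingales are embedded by rapidly increasing frequencies, as in Bourgain \cite{Bo1}. The counting of level sets follows Bohr's staircase construction behind Theorem \ref{jmz}, and the random signs are those of Stein \cite{St}. Karagulyan \cite{Ka} used lacunary trees of functions for a related purpose, with directions chosen freely at each point. The role of anisotropic scaling in this problem is familiar from \cite{LL} and \cite{DGTZ}. Theorem \ref{imp} adapts the observation, found in \cite{LL}, that Stein's conjecture contains Carleson's theorem.

\section{The martingale model: Proof of Theorem \ref{lp}}\label{model}

Let $\T=\R/\Z$. Fix an integer $L\ge1$ and a number $0<q<1$. For $\omega\in\T^L$ let $\tau(\omega)$ be the largest $k\in\{0,\dots,L\}$ such that $\omega_1,\dots,\omega_k\in[0,q]$. For small $\gamma>0$ let $\tau_\gamma$ be the convolution of $\tau$ with a smooth probability density supported in $(-\gamma,\gamma)^L$. This function is smooth and takes values in $[0,L]$. It is locally constant and equal to $\tau$ on the open set $W_\gamma$ of points all of whose coordinates have distance more than $\gamma$ from $\{0,q\}$. Note that $|W_\gamma|\to1$ as $\gamma\to0$.

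Put $b_i=2(L+2)^{n-i}$ and $P=2(L+2)^n$. For $k\in[0,L]^n$, $1\le i\le n$ and $1\le j\le L$ define
\begin{equation}
a_i(k)=\sum_{l<i}b_lk_l,\qquad e_{i,j}(k)=a_i(k)+jb_i,\qquad e(k)=a_n(k)+(k_n+1)b_n.
\end{equation}
All these numbers lie in $[0,P)$.

\begin{lem}\label{digits}
Let $k\in\{0,\dots,L\}^n$. Then $e$ and the $e_{i,j}$ are positive even integers, and the $e_{i,j}$ are pairwise distinct. If $j\le k_i$, then $e_{i,j}\le e-2$. If $j>k_i$, then $e_{i,j}\ge e$, with equality only for $(i,j)=(n,k_n+1)$.
\end{lem}
\begin{proof}
In base $L+2$, the digits of $e_{i,j}/2$ are $(k_1,\dots,k_{i-1},j,0,\dots,0)$ and those of $e/2$ are $(k_1,\dots,k_{n-1},k_n+1)$. Compare these strings lexicographically.
\end{proof}

\begin{lem}\label{avg}
Let $F\in C(\T^d)$, $\kappa\in L^1(\R)$, and let $\nu(R)\in\R^d$ depend on a parameter $R\to\infty$. Suppose that some coordinates, called fast, satisfy $\nu_a(R)\asymp R^{c_a}$ with pairwise distinct $c_a>0$, and that all other coordinates converge. Let $\nu^\infty$ be the vector of these limits, with zeros in the fast coordinates. Let $\mathbb EF$ be obtained from $F$ by integrating out the fast coordinates. Then, uniformly in $z\in\T^d$,
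\begin{equation}
\int F(z-t\nu(R))\kappa(t)\,dt\longrightarrow\int \mathbb EF(z-t\nu^\infty)\kappa(t)\,dt .
\end{equation}
\end{lem}
\begin{proof}
Both sides are bounded by $\|F\|_\infty\|\kappa\|_1$, so it suffices to take $F(z)=e^{2\pi i\alpha\cdot z}$ with $\alpha\in\Z^d$. The left side is then $\widehat\kappa(\alpha\cdot\nu(R))F(z)$. If $\alpha$ has a nonzero fast entry, then $|\alpha\cdot\nu(R)|\to\infty$ and the Riemann--Lebesgue lemma applies. Otherwise $\alpha\cdot\nu(R)\to\alpha\cdot\nu^\infty$.
\end{proof}

We now build a perturbation of a constant field $(1,w)$, where $w=(w_2,\dots,w_n)$. Use the coordinates $y_1=x_1$ and $y_i=x_i-w_ix_1$ for $i\ge2$. Given $K$, put $N_1=0$ and $N_i=(K+1)(N_{i-1}+P+1)$. For large $R$ define
\begin{equation}\label{omega}
\omega_{i,j}(x)=R^{N_i+jb_i}y_i\in\T,\qquad \omega_i=(\omega_{i,1},\dots,\omega_{i,L}),\qquad k_i(x)=\tau_\gamma(\omega_i(x)),
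\end{equation}
\begin{equation}\label{U}
U_i(x)=R^{a_i(k(x))-N_i},\qquad U=(U_2,\dots,U_n).
\end{equation}
All parameters other than $R$ are fixed before $R$ tends to infinity. We record three properties.

First, $U_i$ depends only on $\omega_1,\dots,\omega_{i-1}$. Its derivatives of order at most $K$ are therefore $O(R^{P-N_i+K(N_{i-1}+P)}(\log R)^K)$, and the choice of $N_i$ gives
\begin{equation}\label{small}
\|U\|_{C^K}\to0 .
\end{equation}

Second, for $v=(1,w+U)$ the coordinate $y_i$ moves along the line through $x$ with speed $U_i(x)$, where $U_1=1$. Hence
\begin{equation}\label{speed}
\omega_{i,j}(x-tv(x))=\omega_{i,j}(x)-tR^{e_{i,j}(k(x))}.
\end{equation}

Third, every nontrivial character of $\T^{nL}$ pulls back under $\omega=(\omega_1,\dots,\omega_n)$ to a plane wave whose frequency tends to infinity. By Weyl's criterion, for every cube $D$ and every Riemann integrable $F$,
\begin{equation}\label{equi}
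\frac1{|D|}\int_DF(\omega(x))\,dx\longrightarrow\int_{\T^{nL}}F.
\end{equation}

We turn to Theorem \ref{lp} and take $w=0$. For $g$ on $\T^L$, let $E_kg$ be obtained by integrating out the coordinates with index larger than $k$. Put $E_\tau g(\omega)=(E_{\tau(\omega)}g)(\omega)$. We use the standard example for the sharpness of Doob's inequality. Let $g=\beta^\tau$ with $1<\beta<q^{-1/p}$. Since $|\{\tau\ge k\}|=q^k$, on the set $\{\tau=k\}$ we have
$$E_\tau g\ge\beta^k(1-q)\sum_{0\le j<L-k}(\beta q)^j .$$
As $\beta^pq<1$, it follows that
$$\liminf_{L\to\infty}\frac{\|E_\tau g\|_p}{\|g\|_p}\ge\frac{1-q}{1-\beta q}.$$
The right side tends to $p'$ if we let $\beta\to q^{-1/p}$ and then $q\to1$. For fixed $L$ the operator $E_\tau$ is bounded on $L^p$. Thus, given $0<c<p'$, we find $q$, $L$, $\gamma$ and a trigonometric polynomial $g$ with
\begin{equation}\label{doob}
\|1_{W_\gamma}E_\tau g\|_p>c\|g\|_p .
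\end{equation}

Let $D=[-T,T]^n$. Let $\vartheta$ be smooth with $0\le\vartheta\le1$, equal to one on $[-T-2,T+2]^n$ and supported in $[-T-3,T+3]^n$. Put $f(x)=\vartheta(x)\prod_{i=1}^ng(\omega_i(x))$. Suppose $x\in D$ and $\omega_i(x)\in W_\gamma$ for all $i$, and choose $r=R^{1-e(k(x))}<1$. By Lemma \ref{digits}, the number $rR^{e_{i,j}}$ tends to zero if $j\le k_i$, and the remaining ones are distinct positive powers of $R$. There are finitely many possible values of $k(x)$, so \eqref{speed} and Lemma \ref{avg} give, uniformly in such $x$,
$$A_rf(x)=\prod_{i=1}^nE_\tau g(\omega_i(x))+o(1).$$
By \eqref{equi} and \eqref{doob},
$$\liminf_{R\to\infty}\frac{\|M_vf\|_p}{\|f\|_p}\ge c^n\Big(\frac T{T+3}\Big)^{n/p}.$$
In view of \eqref{small}, letting $T\to\infty$ and $c\to p'$ proves the first inequality of the theorem.

For the second, let $h\mapsto\tilde h$ be the multiplier $-i\pi\,{\rm sign}$ on $\T$. Its norm on $L^p(\T)$ is $h_p$, see \cite{Pi}. Given $c'<h_p$, choose a trigonometric polynomial $h$ with $\|\tilde h\|_p>c'\|h\|_p$, and put
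$$f(x)=\vartheta(x)\,h(\omega_{n,1}(x))\prod_{i<n}g(\omega_i(x)).$$
Let $v^\pm=(1,U_2,\dots,U_{n-1},\pm U_n)$. Suppose $x\in D$ and $\omega_i(x)\in W_\gamma$ for $i<n$. At $x$, the operator $H_{v^\pm}$ multiplies each character $e^{2\pi i\alpha\cdot\omega}$ occurring in $f$ by $m(\xi^\pm)$, where
$$m(\xi)=p.v.\int_{-1}^1e^{-2\pi i\xi t}\frac{dt}t,\qquad \xi^\pm=\sum_{i<n}\sum_j\alpha_{i,j}R^{e_{i,j}}\pm\alpha_{n,1}R^{e_{n,1}}.$$
We have $m(\xi)\to\mp i\pi$ as $\xi\to\pm\infty$. Lemma \ref{digits} with $k_n=0$ shows that for $i<n$ we have $e_{i,j}>e_{n,1}$ exactly if $j>k_i$. Hence $(m(\xi^+)-m(\xi^-))/2$ tends to $-i\pi\,{\rm sign}(\alpha_{n,1})$ if $\alpha_{i,j}=0$ for all $i<n$ and $j>k_i$. Otherwise it tends to zero. This means
$$\tfrac12(H_{v^+}-H_{v^-})f(x)=\tilde h(\omega_{n,1}(x))\prod_{i<n}E_\tau g(\omega_i(x))+o(1).$$
As before, for large $T$ and $R$ one of the two operators has norm at least $c^{n-1}c'$, up to an arbitrarily small error. Theorem \ref{lp} follows.\\

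For $n=2$ and $R$ a power of two, $U_2$ is a power of two at all points used above. There it is the dyadic rounding of the Lipschitz function $\frac32U_2$. Since $v^-$ is a reflection of $v^+$, the constant in the theorem of Guo and Thiele \cite{GT} is at least $p'h_p$, which is of order $(p-1)^{-2}$ as $p\to1$.

\section{Proof of Theorem \ref{main}: Initial reductions}

Both claims in \eqref{div} will follow from a lower bound for
\begin{equation}
B_rf(x)=\int_{r/2<|t|<r}f(x-tv(x))\frac{dt}t .
\end{equation}
Indeed, $B_rf=H_v^{r/2}f-H_v^rf$ and $|B_rf|\le4A_r|f|$. So it suffices to arrange
\begin{equation}\label{goal}
\limsup_{r\to0}|B_rf(x)|=\infty .
\end{equation}
Put
\begin{equation}\label{lambda}
\lambda_L=2^{-nL-2}(100nL)^{-2L}.
\end{equation}
In this section we reduce the theorem to the following statement. The letter $C$ denotes constants that depend only on $n$.

\begin{prop}\label{step}
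For every $L\ge1$ there is $c_L\in(0,1)$ with the following property. Let $u$ be smooth and locally constant on an open set $O\subset Q$. Let $V\subset O$ be open and nonempty, and let $K\ge1$ and $\delta>0$. Then there are a smooth map $u'$, an open set $O'\subset O$, compact sets $S,G\subset V$ and a continuous function $0\le f\le1_S$ such that:
\begin{enumerate}
\item[(i)] $u'-u$ has compact support in $V$, and $\|u'-u\|_{C^K}<\delta$;
\item[(ii)] $u'$ is locally constant on $O'$, and $|O\setminus O'|<\delta$;
\item[(iii)] $|G|\ge c_L|V|$ and $|S|\le C\lambda_LL^{-n}|G|$;
\item[(iv)] for every $x\in G$ there is $0<r<\delta$ such that $B_rf(x)>\lambda_L$, where $B_r$ is taken along $(1,u')$.
\end{enumerate}
\end{prop}

For fixed $r$, the number $B_rf(x)$ is a continuous function of the pair $(x,u'(x))$. As $G$ is compact, there is $\rho>0$ such that (iv) remains true when $u'$ is replaced by any map at uniform distance less than $\rho$ from it.

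We may assume that $\epsilon<1/2$, and that $\epsilon$ is so small that $\|u\|_{C^1}<\epsilon$ implies admissibility. We apply the proposition in steps $a=1,2,\dots$, starting from $u=0$ and $O=Q$. Denote the objects produced in step $a$ by $S_a$, $G_a$, $f_a$, $\rho_a$. In step $a$ we use the order $K+a$ in place of $K$, and
$$\delta=\delta_a=2^{-a}\min(\epsilon,\rho_1,\dots,\rho_{a-1}).$$
The steps are grouped into consecutive rounds $\mathcal A_1,\mathcal A_2,\dots$. At the beginning of round $L$ we set $V=O$. As long as $|V|>2^{-L}$, we apply the proposition with this $L$ and replace $(u,O,V)$ by
$$\big(u',\ O',\ (V\cap O')\setminus(S\cup G)\big).$$
Each step multiplies $|V|$ by at most $1-c_L$, so each round is finite.

By (i), the maps converge in every $C^k$ norm. The limit $u$ is smooth, vanishes outside $Q$ and satisfies $\|u\|_{C^K}<\epsilon$. From now on all operators are taken along the limit field. Since $\sum_{a'>a}\delta_{a'}<\rho_a$, property (iv) of every step holds for this field. Let $E$ be the intersection of all the sets $O$. Then $|E|>1-\epsilon$ by (ii).

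Within one round the sets $S_a$ are pairwise disjoint, and so are the sets $G_a$. Hence $S^L=\bigcup_{a\in\mathcal A_L}S_a$ satisfies
\begin{equation}\label{SL}
|S^L|\le C\lambda_LL^{-n}.
\end{equation}
A point of $E$ that lies in no $G_a$ with $a\in\mathcal A_L$ belongs to $S^L$ or to the last set $V$ of that round. Such points have measure at most $C\lambda_L+2^{-L}$. By the Borel--Cantelli lemma, almost every $x\in E$ has the following property:
\begin{equation}\label{cover}
\text{for every sufficiently large $L$ there is $a\in\mathcal A_L$ with $x\in G_a$.}
\end{equation}

Now let $\Phi$ be given. If $j$ is fixed, $s=2^j/\lambda_L$ and $L\to\infty$, then $\log s/\log\log s\sim2L$, so that $\Phi(s)=o(sL^n)$ by \eqref{phi}. We may therefore choose an increasing sequence $L_j\ge4^j$ such that the numbers $s_j=2^j/\lambda_{L_j}$ satisfy
\begin{equation}\label{choice}
\Phi(s_j)\le4^{-j}s_jL_j^n .
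\end{equation}
Note that $s_{j+1}\ge2s_j$. With independent uniform signs $\sigma_a=\pm1$, define
\begin{equation}
f=\sum_j\frac{s_j}2\sum_{a\in\mathcal A_{L_j}}\sigma_af_a,\qquad f^*=\sum_j\frac{s_j}2\sum_{a\in\mathcal A_{L_j}}f_a,
\end{equation}
and set $f=0$ where $f^*=\infty$. By \eqref{SL} we have $\|f^*\|_1\le C\sum_j2^jL_j^{-n}<\infty$, and almost every point lies in only finitely many of the sets $S^{L_j}$. If $j$ is the last such index, then $|f|\le\frac12\sum_{i\le j}s_i\le s_j$ at that point. Hence, for every choice of signs, \eqref{SL} and \eqref{choice} give
$$\int\Phi(|f|)\le\sum_j\Phi(s_j)|S^{L_j}|\le C\sum_j2^{-j}<\infty .$$

Fix $x\in E$ such that \eqref{cover} holds and $t\mapsto f^*(x-tv(x))$ is integrable on $[-1,1]$. For each $r<1$, the number $B_rf(x)$ is an absolutely convergent series in the signs. By \eqref{cover} and (iv) there are radii $r_j\to0$ such that, for large $j$, one coefficient of the series for $B_{r_j}f(x)$ exceeds $s_j\lambda_{L_j}/2=2^{j-1}$. Flipping the corresponding sign shows that $|B_{r_j}f(x)|\ge2^{j-1}$ with probability at least $1/2$. By Fatou's lemma, \eqref{goal} holds with probability at least $1/2$.

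A change of finitely many signs alters $f$ by a bounded function, and so alters $B_rf(x)$ by a bounded amount. Thus \eqref{goal} is a tail event, and it has probability one. Since $B_rf(x)$ is continuous in $r$, this event is jointly measurable in $x$ and the signs. By Fubini's theorem, some choice of signs gives \eqref{goal} for almost every $x\in E$. This completes the reduction to Proposition \ref{step}.

\section{Proof of Theorem \ref{main}: Main argument}

Choose finitely many disjoint closed cubes in $V$ of total measure at least $|V|/2$. The map $u$ is constant on each of them. We treat the cubes separately, dividing $\delta$ by their number. So let $D$ be one such cube, with $u=w$ on $D$.

We use the construction \eqref{omega}, \eqref{U} with $q=1/2$ and with
$$0<\gamma<\eta:=\frac1{100nL}.$$
It provides about $L^n$ disjoint sets, indexed by the values of $k$, but the averages on these sets have different sizes. We equalize them with further phases. Put $Z=(K+1)(N_n+nP+1)$, so that $Z>4P$, and define
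\begin{equation}
\theta_j(x)=R^{Z+N_2+jb_1}y_2\quad(1\le j\le L),\qquad \zeta_l(x)=R^{Z+lb_1}y_1\quad(1\le l\le2L),
\end{equation}
again modulo one. Let $\Psi=(\omega,\theta,\zeta)$, a map from $\R^n$ to $\T^{nL+3L}$. The exponents attached to any one coordinate $y_i$ are positive and distinct. So $\Psi$ equidistributes in the sense of \eqref{equi}.

Write $|k|=k_1+\dots+k_n$ and $k_0=L-|k|$. Let $\tilde U$ be obtained from $U$ by adding to the component $U_2$ the function
\begin{equation}
U^*(x)=R^{\,e(k(x))-1-k_0(x)b_1-Z-N_2}.
\end{equation}
This function depends only on $\omega(x)$, and $e-1-k_0b_1\le nP$. Its derivatives of order at most $K$ are thus $O(R^{nP-Z+K(N_n+P)}(\log R)^K)$. By \eqref{small} and the choice of $Z$,
\begin{equation}\label{small2}
\|\tilde U\|_{C^K}\to0\qquad\text{as }R\to\infty.
\end{equation}
Moreover, $\tilde U$ is locally constant on the open set where $\omega_i(x)\in W_\gamma$ for all $i$.

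Next we define the test function and the sets on the torus. Let $\phi\in C(\T)$ satisfy $1_{[\eta,1/2-\eta]}\le\phi\le1_{[0,1/2]}$, and let $\mu=\int\phi$. Put $\chi(s)=\phi(s/(2\eta))$ for $s\in[0,\eta]$, and $\chi=0$ elsewhere on $\T$. Then $\chi$ is continuous and $\int\chi=2\eta\mu$. Define
\begin{equation}
F(\omega,\theta,\zeta)=\prod_{i,j}\phi(\omega_{i,j})\prod_{j=1}^L\phi(\theta_j)\prod_{l=1}^{2L}\chi(\zeta_l).
\end{equation}
This function is supported in the box $\mathcal S=[0,1/2]^{nL+L}\times[0,\eta]^{2L}$, and by \eqref{lambda}
\begin{equation}\label{Smeas}
|\mathcal S|=2^{-nL-L}\eta^{2L}=4\cdot2^{-L}\lambda_L .
\end{equation}

Let $k$ be a vector of $n$ nonnegative integers with $|k|\le L-1$, so that $1\le k_0\le L$. Put
\begin{equation}\label{psi}
\psi_j=\theta_j-\zeta_{j+k_1}\qquad(1\le j\le L).
\end{equation}
The map $(\omega,\theta,\zeta)\mapsto(\omega,\psi,\zeta)$ is a measure preserving automorphism of the torus. With $I=[\eta,1/2-2\eta]$, let $\mathcal G_k$ be the compact set defined by
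\begin{equation}\label{Gk}
\begin{split}
&\omega_{i,j}\in I\ \text{ for }j\le k_i,\qquad \omega_{i,k_i+1}\in[9/16,5/8]\qquad(1\le i\le n),\\
&\psi_j\in I\ \text{ for }j\le k_0 .
\end{split}
\end{equation}
On $\mathcal G_k$ we have $\tau_\gamma(\omega_i)=\tau(\omega_i)=k_i$, because the first $k_i+1$ coordinates of $\omega_i$ have distance at least $\eta$ from $\{0,1/2\}$. In particular, the sets $\mathcal G_k$ are pairwise disjoint. Each has measure
$$16^{-n}|I|^{|k|+k_0}=16^{-n}2^{-L}(1-6\eta)^L\ge16^{-n}2^{-L-1}.$$
There are $\binom{L+n-1}{n}\ge L^n/n!$ choices of $k$. By \eqref{Smeas}, the union $\mathcal G$ of the sets $\mathcal G_k$ satisfies
\begin{equation}\label{ratio}
|\mathcal S|\le C\lambda_LL^{-n}|\mathcal G| .
\end{equation}

\begin{lem}\label{key}
Let $v=(1,w+\tilde U)$ and let $R$ be sufficiently large. If $\Psi(x)\in\mathcal G_k$ and $r=\frac14R^{-e(k)}$, then $B_r(F\circ\Psi)(x)>\lambda_L$.
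\end{lem}
\begin{proof}
We have $k(x)=k$. Along the line through $x$, the coordinate $y_2$ moves with speed $U_2(x)+U^*(x)$, where $U_2(x)=R^{k_1b_1-N_2}$. Hence $\theta_j$ moves with speed
$$R^{Z+(j+k_1)b_1}+R^{e-1+(j-k_0)b_1}.$$
The first term is exactly the speed of $\zeta_{j+k_1}$, and so it cancels in \eqref{psi}. The term $U^*$ changes the speed of $\omega_{2,j}$ by at most $R^{e-Z+P}$, and does not affect the other $\omega_{i,j}$. In the coordinates $(\omega,\psi,\zeta)$, the speeds multiplied by $r$ are therefore
\begin{equation}\label{speeds}
\omega_{i,j}:\ \tfrac14R^{e_{i,j}-e}+o(1),\qquad \psi_j:\ \tfrac14R^{(j-k_0)b_1-1},\qquad \zeta_l:\ \tfrac14R^{Z+lb_1-e}.
\end{equation}
By Lemma \ref{digits}, these numbers tend to zero for $\omega_{i,j}$ with $j\le k_i$ and for $\psi_j$ with $j\le k_0$. For $\omega_{n,k_n+1}$ the limit is $1/4$.

All other exponents in \eqref{speeds} are positive. They are also pairwise distinct. Those of the $\omega_{i,j}$ are distinct, even and less than $P$. Those of the $\psi_j$ are distinct, odd and less than $P$. Those of the $\zeta_l$ are distinct and larger than $P$.

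We apply Lemma \ref{avg} with $\kappa(t)=t^{-1}1_{\{1/2<|t|<1\}}$ to the function
$$F=\prod_{i,j}\phi(\omega_{i,j})\prod_j\phi(\psi_j+\zeta_{j+k_1})\prod_l\chi(\zeta_l),$$
and evaluate the limit at a point of $\mathcal G_k$.

The factors $\phi(\omega_{i,j})$ with $j\le k_i$ equal one. So do the factors $\phi(\psi_j+\zeta_{j+k_1})$ with $j\le k_0$, whenever $\zeta_{j+k_1}$ lies in the support of $\chi$. There are $nL-|k|-1$ fast coordinates $\omega_{i,j}$ and $L-k_0=|k|$ fast coordinates $\psi_j$. Integrating each of them gives a factor $\mu$. After that, each $\zeta_l$ gives a factor $2\eta\mu$. Thus, uniformly in $x$,
\begin{equation}\label{limit}
B_r(F\circ\Psi)(x)=\mu^{nL-1}(2\eta\mu)^{2L}\int\phi\big(\omega_{n,k_n+1}(x)-t/4\big)\kappa(t)\,dt+o(1).
\end{equation}
Note that the factor in front of the integral does not depend on $k$.

Since $\omega_{n,k_n+1}(x)\in[9/16,5/8]$, the function $\phi$ in the integral vanishes for $-1<t<0$ and equals one for $3/4<t<1$. The integral is therefore at least $1/4$. As $2\mu\ge1-4\eta$, the main term of \eqref{limit} is at least
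$$\tfrac12\,2^{-nL}\eta^{2L}(1-4\eta)^{(n+2)L}\ge\tfrac32\lambda_L .$$
There are finitely many $k$, so the lemma follows.
\end{proof}

It remains to localize. Let $D''\subset D'$ be closed cubes concentric with $D$, with $D''$ in the interior of $D'$ and $D'$ in the interior of $D$. Choose them so that $|D\setminus D'|<\delta/2$ and $|D''|\ge|D|/2$. Let $\vartheta$ be smooth with $0\le\vartheta\le1$, equal to one on $D'$ and supported in the interior of $D$. Choose $\gamma$ so small that $|D|(1-|W_\gamma|^n)<\delta/4$. Define
\begin{equation}
u'=u+\vartheta\tilde U,\qquad f=\vartheta\cdot F\circ\Psi,\qquad S=D\cap\Psi^{-1}(\mathcal S),\qquad G=D''\cap\Psi^{-1}(\mathcal G).
\end{equation}
We check the four properties of Proposition \ref{step} for large $R$.

Property (i) follows from \eqref{small2}.

The map $u'$ is locally constant on the set of interior points of $D'$ at which $\omega_i(x)\in W_\gamma$ for all $i$. By equidistribution, this open set omits a part of $D$ of measure less than $\delta$. Let $O'$ consist of these sets, one for each cube, together with the part of $O$ outside the cubes. This gives (ii).

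The sets $\mathcal S$ and $\mathcal G$ are Jordan measurable, so $|S|\to|D||\mathcal S|$ and $|G|\to|D''||\mathcal G|$. Summing over the cubes and using \eqref{ratio}, we obtain (iii) with $c_L=|\mathcal G|/6$.

Finally, the radii in Lemma \ref{key} tend to zero. Hence the corresponding segments through points of $D''$ stay in $D'$, where $\vartheta=1$. So (iv) follows from that lemma.

This proves Proposition \ref{step}, and with it Theorem \ref{main}.

\section{From Hilbert transforms to averages: Proof of Theorem \ref{imp}}

Let $v$ be admissible in $\R^n$, and let $f\ge0$ be smooth and compactly supported. For $N\in\R$ put
\begin{equation}
T_Nf(x)=p.v.\int_{-1}^1f(x-tv(x))e^{iNt}\frac{dt}t .
\end{equation}
This is a continuous function of $N$.

Let $N(\cdot)\in C_c^\infty(\R^n)$ be real. For small $\delta>0$, the field $\tilde v(x,z)=(v(x),\delta N(x))$ is admissible in $\R^{n+1}$. Let $\vartheta$ be smooth with $0\le\vartheta\le1$, equal to one on $[-T-1,T+1]$ and supported in $[-T-2,T+2]$. The function $\tilde f(x,z)=f(x)e^{-iz/\delta}\vartheta(z)$ satisfies
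$$H_{\tilde v}\tilde f(x,z)=e^{-iz/\delta}\,T_{N(x)}f(x)\qquad(|z|\le T).$$
Letting $T\to\infty$, we obtain $\|T_{N(\cdot)}f\|_p\le{\bf H}_{n+1,p}\|f\|_p$. Every bounded measurable $N(\cdot)$ is an almost everywhere limit of smooth compactly supported functions, so Fatou's lemma extends the inequality to such $N(\cdot)$. Linearizing the supremum over finite sets of values of $N$ gives
\begin{equation}\label{carl}
\big\|\sup_N|T_Nf|\big\|_p\le{\bf H}_{n+1,p}\|f\|_p .
\end{equation}

For $0<r<1$ we have
$$\frac r{2i}\int_0^{1/r}(T_N-T_{-N})f(x)\,dN=\int_{-1}^1f(x-tv(x))\,\frac{r(1-\cos(t/r))}{t^2}\,dt\ge\frac23A_rf(x),$$
because the kernel is nonnegative and at least $1/(3r)$ for $|t|\le r$. The left side is at most $\sup_N|T_Nf(x)|$. So \eqref{carl} yields $\|M_vf\|_p\le\frac32{\bf H}_{n+1,p}\|f\|_p$. Each $A_r$ is bounded on $L^p$, and the supremum may be exhausted by finite sets of radii. Hence the inequality extends by density to all $f\in L^p(\R^n)$, which proves Theorem \ref{imp}.

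\end{document}
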